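\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{properties}[theorem]{Elementary Properties}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}
\title[Fourier dimension of GMC over any measure]{The exact Fourier dimension of Gaussian multiplicative chaos over an arbitrary background measure}
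\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Fourier dimension of sub-critical Gaussian multiplicative chaos over an arbitrary background measure, in every dimension. It is almost surely the value of a deterministic minimization problem built from the wave packets of that measure. In particular, the chaos has polynomial Fourier decay if and only if its background measure does, and for Frostman measures we find the sharp bound on the loss in the exponent. The proof compares truncated means of the localized chaos with wave packets from which a set of small $\gamma^2/2$-dimensional content has been removed.
\end{abstract}

\maketitle

\section{Introduction}

A multiplicative chaos has two ingredients: a random field and a deterministic background measure $\nu$. Its Fourier decay is now well understood when $\nu$ is Lebesgue measure on a regular domain, or the surface measure of a curved hypersurface. This paper treats abstract background measures, the case proposed by Lin, Qiu and Tan \cite{LQT24,LQT25} as the last stage of their programme. For Gaussian multiplicative chaos (GMC) we compute the Fourier dimension exactly, assuming only that $\nu$ is compactly supported and sub-critical.

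Informally, we look for the supremum of those $s$ for which, almost surely,
\[
\Big|\int e^{-2\pi \mathrm{i}\xi\cdot x}\,e^{\gamma X(x)-\frac{\gamma^2}{2}\E[X(x)^2]}\,\nu(\mathrm{d}x)\Big|^2=O(|\xi|^{-s}).
\]
The answer depends on the \emph{wave packets} of $\nu$, that is, on the Fourier transforms of its smooth restrictions to small cubes. Three effects compete.
\begin{itemize}
\item The random weights destroy the cancellation between packets with the same frequency, so that their squares add up.
\item Different frequencies may be carried by different cubes. The worst frequency then selects a cube with an exceptionally large weight.
\item The weights damp any part of a packet that is carried by a set of dimension less than $\gamma^2/2$. This can make the Fourier dimension of the chaos \emph{larger} than that of $\nu$.
\end{itemize}

\subsection{Background on GMC}
GMC was constructed by Kahane \cite{Kah85}; see \cite{Ber17,Sha16} for modern treatments. Falconer and Jin \cite{FJ19} obtained polynomial Fourier decay in the plane for small $\gamma$. Garban and Vargas \cite{GV23} proved that sub-critical GMC on the circle is a Rajchman measure, and asked whether its Fourier and correlation dimensions agree. Lin, Qiu and Tan \cite{LQT24} answered this affirmatively in dimension one, after the corresponding results for Mandelbrot cascades in \cite{CHQW24,CLS25}. Cubes and tori of higher dimension were studied in \cite{LQT25,CLQ25}, and cascades on curved arcs in \cite{RS26,CFQ26}.

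The closest work is that of Orsoni and Verreault \cite{OV26}. For smooth log-correlated covariances, they find the Fourier dimension on tori, on Lipschitz domains with a flat boundary patch, on smooth uniformly convex domains, and on the boundaries of the latter. All these exact results use the smooth structure of $\nu$, through explicit oscillatory integrals or integration by parts. We know of no earlier formula for a general $\nu$, nor of a criterion for the Fourier dimension to be positive.

\subsection{Main result}
Let $U\subset\R^d$ be open, and let $X$ be a centered Gaussian field on $U$ with
\begin{equation}\label{kernel}
\E[X(x)X(y)]=\log\frac1{|x-y|}+g(x,y),\qquad g\in C^\infty(U\times U).
\end{equation}
Let $\nu\neq0$ be a finite positive measure with compact support in $U$. Fix $\gamma>0$, put
\[
a:=\gamma^2/2,
\]
and let $\mu=e^{\gamma X-a\E[X^2]}\nu$ be the associated GMC. Write $\D_k$ for the dyadic cubes of \emph{level} $k\ge0$, that is, of side $2^{-k}$. Throughout we assume \emph{sub-criticality}:
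\begin{equation}\label{sub}
\dim_p(\nu):=\liminf_{k\to\infty}\frac{\log_2\sum_{I\in\D_k}\nu(I)^p}{-(p-1)k}>a\quad\text{for some }p>1.
\end{equation}
This follows from the usual assumption that $\nu$ has finite $\alpha$-energy for some $\alpha>a$. For Lebesgue measure it reads $\gamma<\sqrt{2d}$.

A cube $Q$ has side $\ell(Q)$, center $x_Q$ and concentric dilates $cQ$. Let $(\varphi_Q)_{Q\in\D_k}$ be a smooth non-negative partition of unity with $\supp\varphi_Q\subset2Q$ and $\varphi_Q>0$ on $\overline Q$. Let $0\le\omega_Q\le1$ be smooth, equal to $0$ on $9Q$ and to $1$ outside $11Q$. Each of the two families is obtained from one function by translations and dilations. Put $e_\xi(x)=e^{-2\pi\mathrm{i}\xi\cdot x}$ and $\Xi_n=\{2^n\le|\xi|\le2^{n+1}\}$. For a complex measure $u$, set
\begin{equation}\label{norm}
\|u\|_k^2:=2^{-kd}\int_{\R^d}|\widehat u(\zeta)|^2\,(1+4^{-k}|\zeta|^2)^{-d}\,\mathrm{d}\zeta .
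\end{equation}
For $I\in\D_k$, the number $\|\varphi_Ie_\xi\nu\|_k$ is the size of the wave packet of $\nu$ at position $I$ and frequency $\xi$. We need the part of it that survives when small holes are cut out.

\begin{definition*}[Pruned amplitude]
For a finite, possibly empty, family $\cE$ of dyadic cubes, put
\[
\chi_\cE:=\prod_{Q\in\cE}\omega_Q,\qquad c_I(\cE):=\sum_{Q\in\cE}\Big(\frac{\ell(Q)}{\ell(I)}\Big)^{a}.
\]
For $\eps\in(0,1/2)$, $I\in\D_k$ and large $|\xi|$, define
\begin{equation}\label{amp}
A_I(\xi)=A^\eps_I(\xi):=\inf_{\cE:\ c_I(\cE)\le|\xi|^{-\eps}}\ \ \sup_{\cE'\supset\cE:\ c_I(\cE')\le1/2}\ \|\varphi_I\chi_{\cE'}e_\xi\nu\|_k .
\end{equation}
\end{definition*}

For $\alpha\ge0$, let
\[
D_\gamma(\alpha):=\begin{cases}\alpha-\gamma^2&\text{if }\alpha\ge2\gamma^2,\\ (\sqrt{2\alpha}-\gamma)^2&\text{if }\alpha\le2\gamma^2.\end{cases}
\]
Thus $D_\gamma(1)$ is the exponent of \cite{LQT24}. If $\pi$ is a measure on $\D_k$ and $Q$ is a coarser dyadic cube, $\pi(Q)$ denotes the mass of the cubes inside $Q$.

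\begin{definition*}[Trees and their cost]
An \emph{$(n,\eps)$-tree} consists of integers $0\le j\le k$, numbers $\alpha_1,\dots,\alpha_k\ge0$, a finitely supported probability measure $\pi$ on $\D_k$, and a frequency $\xi_J\in\Xi_n$ for each $J\in\D_j$ with $\pi(J)>0$. With $h(i)=\alpha_1+\dots+\alpha_i$, we require for all $Q\in\D_i$ that
\begin{equation}\label{tree}
\pi(Q)\le\begin{cases}2^{\eps n-h(i)}&\text{if }0\le i\le j,\\ 2^{\eps n+h(j)-h(i)}\,\pi(J)&\text{if }j<i\le k\text{ and }Q\subset J\in\D_j.\end{cases}
\end{equation}
Its amplitude is $\lambda=\min\{A_I(\xi_J):I\in\D_k,\ \pi(I)>0,\ I\subset J\in\D_j\}$, and
\begin{equation}\label{cost}
\cost:=2\log_2\frac{2^{-h(k)}}{\lambda}+\sum_{i\le j}(\sqrt{2\alpha_i}-\gamma)^2+\sum_{j<i\le k}D_\gamma(\alpha_i).
\end{equation}
\end{definition*}

The number $\alpha_i$ plays the role of the dimension of the tree at scale $2^{-i}$. The first $j$ levels serve to select one cube with a large weight, together with its frequency. The remaining levels collect the packets with that frequency. Finally, set
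\[
\bD^\eps_\gamma(\nu):=\liminf_{n\to\infty}\ \frac1n\ \inf_{(n,\eps)\text{-trees}}\cost,\qquad \bD_\gamma(\nu):=\lim_{\eps\downarrow0}\bD^\eps_\gamma(\nu).
\]
The limit exists because both the amplitudes and the set of trees increase with $\eps$. No randomness enters these definitions.

\begin{theorem}\label{main}
Under \eqref{kernel} and \eqref{sub}, almost surely,
\[
\dim_F(\mu)=\min\{d,\bD_\gamma(\nu)\}.
\]
\end{theorem}

For a smooth density, the optimal tree has $j=0$, $k=n$ and $\alpha_i=d$, which gives $D_\gamma(d)$. For the sphere, the value $\frac12(\sqrt{2(d-1)}-\gamma)^2$ found in \cite{OV26} corresponds to $j=k\approx n/2$ and $\alpha_i=d-1$, with $\xi_J$ normal to the sphere at $J$. The theorem does not address the critical case, rough remainders $g$, or logarithmic corrections.

\subsection{Inheritance of Fourier decay and explicit values}

\begin{corollary}\label{cor-iff}
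Almost surely, $\dim_F(\mu)>0$ if and only if $\dim_F(\nu)>0$.
\end{corollary}

\begin{corollary}\label{cor-frost}
Suppose that $\nu(Q)\le C\ell(Q)^\alpha$ for all cubes $Q$, and that $\gamma<\sqrt{2\alpha}$. Then, almost surely,
\[
\dim_F(\mu)\ge\Big(1-\frac{\gamma}{\sqrt{2\alpha}}\Big)^2\dim_F(\nu).
\]
\end{corollary}

By \cite{OV26}, equality holds for spheres, with $\alpha=d-1$ and every sub-critical $\gamma$. Both corollaries apply to deterministic fractal measures, such as the Patterson--Sullivan measures of \cite{BD17}. At the other extreme from the sphere are the measures whose packets are evenly spread.

\begin{corollary}\label{cor-salem}
Let $a<\alpha\le d$. Suppose that $\supp\nu$ has upper box dimension at most $\alpha$ and that, for every $s\in(0,\alpha)$, every dyadic cube $Q$ and every $\zeta\in\R^d$,
\begin{equation}\label{locsalem}
\nu(Q)\le C_s\ell(Q)^s,\qquad|\widehat{\varphi_Q\nu}(\zeta)|^2\le C_s\ell(Q)^s(1+|\zeta|)^{-s}.
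\end{equation}
Then $\dim_F(\mu)=D_\gamma(\alpha)$ almost surely. These hypotheses hold almost surely, with $\alpha=2$, when $d\ge2$ and $\nu$ is the occupation measure of an independent Brownian motion stopped on leaving a ball compactly contained in $U$.
\end{corollary}

For the planar free field, the last measure $\mu$ is the occupation measure of a stopped Liouville Brownian motion \cite{GRV16,Ber15}. Its Fourier dimension is therefore $2-\gamma^2$ for $\gamma\le1$, and $(2-\gamma)^2$ for $1\le\gamma<2$. Lebesgue measure on $[0,1]$ satisfies \eqref{locsalem} with $\alpha=1$, which recovers the value of \cite{LQT24}.

\begin{corollary}\label{cor-insert}
Let $\nu=|x|^{-b}\psi(x)\,\mathrm{d}x$, where $0<b<d$, $0\le\psi\in C_c^\infty(U)$ and $\psi(0)>0$. If $\gamma<\sqrt{2d}$, then, almost surely,
\[
\dim_F(\mu)=\min\{D_\gamma(d),\ 2(d-b)+\gamma^2\}.
\]
\end{corollary}

Here $\dim_F(\nu)=\min\{d,2(d-b)\}$. For $d=1$, $b=0.9$ and $\gamma^2=0.3$, the chaos raises the Fourier dimension from $0.2$ to $0.5$. Hence the holes cannot be omitted from \eqref{amp}. The same damping at a fixed point underlies a conjecture in \cite{OV26} on boundaries of finite type.

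\subsection{Outline of the proof of Theorem \ref{main}}
Since $\E[\mu]=\nu$, an $L^p$-bound with $p\ge1$ on $\widehat\mu$, as in the martingale method of \cite{CHQW24,LQT24}, can never give more decay than $\widehat\nu$ has. By Corollary~\ref{cor-insert}, a different argument is needed. Let $W_I$ be the weight that the first $k$ layers of the field give to $I\in\D_k$. We compare
\begin{equation}\label{HS}
H_k(\xi):=\sum_{I\in\D_k}\|\varphi_Ie_\xi\mu\|_k^2\qquad\text{and}\qquad S_k(\xi):=\sum_{I\in\D_k}W_I^2A_I(\xi)^2 .
\end{equation}
The second sum involves no random cancellation. In \S\ref{sec-init} we show that its largest value is governed by the least cost of a tree. This is a computation of the type made for the generalized random energy model \cite{Der85,CCP87}, carried out with flows and second moments as in percolation on trees \cite{Lyo92}. Two-level sums of a similar kind appear in \cite{RS26}.

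\subsubsection{The upper bound}
Decay of $\widehat\mu$ bounds every $H_k$. Truncate the packets of the fine part of the chaos at thresholds that shrink by the factor $2^{-a}$ at each level. If truncation were likely on a set of large $a$-dimensional content, that set would contain $\gamma$-thick points, and some $H_k$ would be too large. So truncation matters only on a small family of holes (Proposition~\ref{prop-cut}). Away from the holes, the truncated means telescope to a pruned packet of $\nu$ (Proposition~\ref{prop-prune}). The cut-off functions in this step follow Harvey and Polking's treatment of removable singularities \cite{HP70}. The outcome is a bound for $S_k$ in terms of the $H_i$.

\subsubsection{The lower bound via descent through the scales}
At very fine levels $H_k$ is trivially small. If $H_k$ is small for all $k\ge l$, then the localized chaos concentrates around its truncated mean, and the same two propositions bound this mean by $S_l$. This extends the estimate to a block of coarser levels. After boundedly many blocks we reach $H_0$, which controls $|\widehat\mu(\xi)|^2$. Throughout, cubes are split into independent classes as in the odd-even decomposition of \cite{LQT24}.

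\section{Preliminaries}

Constants $C$ may depend on $d$, $\gamma$, $\nu$ and the fixed cut-off functions, but never on $\eps$. Since $\dim_p(\nu)$ is non-increasing in $p$, by \eqref{sub} we can fix $p\in(1,2]$ and $\alpha_0$ with
\begin{equation}\label{Lp}
\sum_{I\in\D_k}\nu(I)^p\le C2^{-(p-1)\alpha_0k},\qquad c_*:=(p-1)(\alpha_0-ap)>0 .
\end{equation}

\subsection{Fourier dimension and local norms}
We use the definition
\[
\dim_F(\mu)=\sup\{s\in[0,d):|\widehat\mu(\xi)|^2=O(|\xi|^{-s})\}.
\]
Multiplying a compactly supported measure by a smooth function convolves its Fourier transform with a Schwartz function. Hence a smooth positive factor does not change $\dim_F$. Put $|f|_{k,E}=\max_{|\beta|\le d}2^{-k|\beta|}\sup_E|\partial^\beta f|$.

\begin{lemma}
Let $0\le j\le k$. Let $u$ and $u_I$, $I\in\D_k$, be complex measures with $\supp u_I\subset2I$. Then:
\begin{itemize}
\item[(N1)] $\|u\|_k\le C|u|(\R^d)$ and $\|u\|_j\le2^{d(k-j)/2}\|u\|_k$;
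\item[(N2)] $\|fu_I\|_k\le C|f|_{k,3I}\|u_I\|_k$;
\item[(N3)] $|\widehat{u_I}(0)|\le C\|u_I\|_k$ and $\|u_I\|_j\le C\|u_I\|_k$;
\item[(N4)] $\sum_I\|\varphi_Iu\|_k^2\le C\|u\|_k^2$ and $\|\sum_Iu_I\|_k^2\le C\sum_I\|u_I\|_k^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(N1) is read off from \eqref{norm}. After dilation by $2^k$, the norm $\|\cdot\|_k$ is equivalent to the dual norm of the Sobolev space $H^d(\R^d)$. Leibniz's rule then gives (N2) and (N4). Testing $u_I$ against a bump times $e_\zeta$ gives $|\widehat{u_I}(\zeta)|\le C\|u_I\|_k$ for $|\zeta|\le2^k$. For $|\zeta|>2^k$, the weight in \eqref{norm} at level $j$ is at most $2^d$ times the weight at level $k$. This proves (N3).
\end{proof}

\begin{lemma}\label{lem-decay}
If $0\le s<d$ and $|\widehat u(\zeta)|^2\le B(1+|\zeta|)^{-s}$ for all $\zeta$, then $\|e_\xi u\|_k^2\le C_sB2^{-sn}$ for all $k\ge0$ and $\xi\in\Xi_n$.
\end{lemma}

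\begin{proof}
The weight in \eqref{norm} has integral $C$ and is at most $|\zeta|^{-d}$. Where $|\xi+\zeta|\ge2^{n-1}$, use the first fact. On the remaining ball the weight is at most $C2^{-dn}$, and the integral of $|\widehat u(\xi+\zeta)|^2$ is at most $C_sB2^{(d-s)n}$.
\end{proof}

\subsection{Cutting holes}
Let $I\in\D_k$ and $c_I(\cE)\le1/2$. Then $\cE_i:=\cE\cap\D_i$ is empty for $i\le k$, and $\#\cE_i\le2^{a(i-k)}$. Let $\chi_i$ be the product of the $\omega_Q$ over the cubes of $\cE$ of level at most $i$. Let $O_i$ be the union of the $11Q$ over the other cubes of $\cE$.

\begin{lemma}\label{lem-holes}
Let $i\ge k$.
\begin{itemize}
\item[(a)] $|\chi_i|_{i,\R^d}\le C$.
\item[(b)] $\nu(O_i)\le C2^{-c_*i/p}$. If $\nu(Q)\le C\ell(Q)^\alpha$ for all $Q$, with $\alpha>a$, then $\nu(O_i)\le C_\alpha2^{-\alpha k-(\alpha-a)(i-k)}$.
\item[(c)] There are families $\mathcal R_r\subset\D_r$ of at most $C2^{a(r-k)}$ cubes inside $3I$ such that, for every complex measure $u$,
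\[
\|\varphi_I\chi_\cE u\|_k\le C\sum_{r=k}^{i}\sum_{R\in\mathcal R_r}\|\varphi_Ru\|_r+C|u|(2I\cap O_i).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The cubes $11Q$ of a given level have bounded overlap. So a derivative of $\chi_i$ of order $m\le d$ is at most $C(\sum_{r\le i}2^r)^m$, which is (a). By H\"older's inequality and \eqref{Lp}, $\sum_{Q\in\cE_r}\nu(11Q)\le C2^{(a-\alpha_0)r(p-1)/p}$. Under the second hypothesis of (b), this sum is at most $C2^{a(r-k)-\alpha r}$. Summing over $r>i$ gives (b). For (c), write
\[
\chi_\cE=1+\sum_{r=k+1}^i(\chi_r-\chi_{r-1})+(\chi_\cE-\chi_i).
\]
The $r$-th difference is supported in $\bigcup_{Q\in\cE_r}11Q$. Split it with $(\varphi_R)_{R\in\D_r}$ and use (a), (N2) and (N3). The last term is supported in $O_i$, and (N1) applies.
\end{proof}

\subsection{Three classical tools}\leavevmode

\emph{Max-flow min-cut} \cite[Chapter~3]{LP16}. Give non-negative capacities to the vertices of a finite rooted forest. Consider measures on the leaves for which the mass below each vertex is at most its capacity. Their largest total mass equals the least total capacity of a set of vertices that meets every path from a root to a leaf.

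\emph{Bernstein's inequality} \cite{Pin94}. Consider independent centered Hilbert-valued variables, of norm at most $b$, whose second moments sum to at most $v^2$. Their sum has norm at least $x$ with probability at most $2\exp(-x^2/(2v^2+2bx/3))$.

\emph{Gaussian concentration} \cite{Led01}. Let $Y$ be a finite Gaussian vector whose coordinates have variance at most $v^2$. If $\Psi$ is $1$-Lipschitz for the supremum norm, then $\PP(|\Psi(Y)-\E\Psi(Y)|>x)\le2e^{-x^2/(2v^2)}$.

\section{Construction of GMC via a smooth finite-range decomposition}

Let $\phi\ge0$ be smooth, radial and supported in $\{|x|\le1/4\}$, with $\|\phi\|_2=1$. Put $\mathsf k=\phi*\phi$. Let $g_1,g_2,\dots$ be independent smooth centered Gaussian fields on $\R^d$ with
\[
\E[g_i(x)g_i(y)]=\int_{2^{i-1}}^{2^i}\mathsf k(z(x-y))\frac{\mathrm{d}z}z .
\]
Each has variance $\log2$. Set $X^*=\sum_{i\ge1}g_i$ and
\[
X_k=\sum_{i=1}^kg_i,\qquad w_i=2^{-a}e^{\gamma g_i},\qquad\rho_k=\prod_{i=1}^kw_i,\qquad W_I=\rho_k(x_I)\quad(I\in\D_k).
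\]
Let $\mu^{(k)}$ be the almost sure weak limit of the martingale $w_{k+1}\cdots w_i\,\nu$ as $i\to\infty$. We write $\PP_k$ and $\E_k$ for probability and expectation given $g_1,\dots,g_k$.

By \eqref{Lp} and the Borel--Cantelli lemma, $\nu$ is a countable sum of measures of finite $\alpha$-energy, for any $\alpha\in(a,\alpha_0)$. Hence the chaos of a field \eqref{kernel} over $\nu$ exists and does not depend on the regularization, and $\mu^{(0)}$ is the chaos of $X^*$ \cite{Ber17,Sha16}. The following reduction is the one used in \cite{OV26}.

\begin{lemma}
The law of $\dim_F(\mu)$ is the same for $X$ and for $X^*$.
\end{lemma}

\begin{proof}
The covariance of $X^*$ at distance $x$ is a constant plus $\log(1/|x|)-\int_0^1(\mathsf k(zx)-1)\,\mathrm{d}z/z$. So the covariance of $X$ minus that of $X^*$ is a smooth symmetric kernel $f$. Cut $f$ off outside a neighborhood of $\supp\nu\times\supp\nu$ and regard it as a kernel on a large torus. Its matrix $(f_{mm'})$ in the Fourier basis decays rapidly. Let $f_-$ be the smooth kernel whose matrix is diagonal, with entries $\sum_{m'}|f_{mm'}|$. Both $f_-$ and $f+f_-$ are positive definite. Thus $X+Z$ and $X^*+Z^*$ have the same law near $\supp\nu$, for suitable independent smooth Gaussian fields $Z$ and $Z^*$. Adding such a field multiplies the chaos by a smooth positive function.
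\end{proof}

From now on $X=X^*$ and $\mu=\mu^{(0)}$.

\begin{properties}\leavevmode
\begin{itemize}
\item[(P1)] $\mu=\rho_k\mu^{(k)}$ and $\mu^{(k)}=w_{k+1}\mu^{(k+1)}$. Moreover $\E[w_i(x)^q]=2^{aq(q-1)}$.
\item[(P2)] The field $g_i$ is stationary and has the law of $g_1(2^{i-1}\,\cdot)$. Its restrictions to sets at distance at least $2^{-i}$ are independent.
\item[(P3)] Suppose that, given $g_1,\dots,g_k$, a random variable attached to each $Q\in\D_k$ depends only on the restrictions of $(g_i)_{i>k}$ to $2Q$. Then these variables split into $3^d$ classes, each of which is independent under $\PP_k$.
\end{itemize}
\end{properties}

\begin{lemma}\label{lem-mom}
We have $\E[\mu^{(k)}]=\nu$, and
\[
\sum_{Q\in\D_k}\E[\mu^{(k)}(Q)^p]\le C2^{-(p-1)\alpha_0k},\qquad\sum_{Q\in\D_k}\E[\mu(Q)^p]\le C2^{-c_*k}.
\]
\end{lemma}

\begin{proof}
For $i\ge k$, the increment of the martingale converging to $\mu^{(k)}(Q)$ is the sum, over $R\in\D_i$ inside $Q$, of $\int_Rw_{k+1}\cdots w_i(w_{i+1}-1)\,\mathrm{d}\nu$. These terms are centered under $\PP_i$, and (P3) applies to them. By Jensen's inequality their $p$-th moments are at most $C2^{ap(p-1)(i-k)}\nu(R)^p$. As in \cite{LQT24}, apply the inequality $\E|\sum_rd_r|^p\le2\sum_r\E|d_r|^p$ for martingale differences \cite{vBE65} twice, in $i$ and then in $R$. By \eqref{Lp}, the resulting series in $i$ is geometric with ratio $2^{-c_*}$. This gives convergence in $L^p$ and the first two claims. The third follows from (P1) and Jensen's inequality, conditionally on $\mu^{(k)}$.
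\end{proof}

\section{Initial steps in the proof of Theorem \ref{main}}\label{sec-init}

\subsection{Elementary bounds for the cost}
For $x\ge0$, put
\[
G_1(x)=2\gamma\sqrt{2x}-\gamma^2,\qquad G_2(x)=\max_{0\le v\le\sqrt{2x}}\Big(2\gamma v-\gamma^2+x-\frac{v^2}2\Big)=2x-D_\gamma(x).
\]
The maximum is attained at $v=\min\{\sqrt{2x},2\gamma\}$, and $G_2$ is increasing and concave. Then \eqref{cost} becomes
\[
\cost=-2\log_2\lambda-\Gamma,\qquad\Gamma:=\sum_{i\le j}G_1(\alpha_i)+\sum_{j<i\le k}G_2(\alpha_i).
\]
Since $2\gamma v\le v^2/q+q\gamma^2$, for every $q>0$ we have
\begin{equation}\label{G}
G_1(x)\le\tfrac2qx+(q-1)\gamma^2,\qquad G_1(x)\le G_2(x)\le\max\{1,\tfrac2q\}x+(q-1)\gamma^2 .
\end{equation}
By \eqref{tree},
\begin{equation}\label{many}
\pi\text{ charges at least }2^{h(i)-2\eps n}\text{ cubes of }\D_i,\qquad0\le i\le k.
\end{equation}
Also $A_I(\xi)\le C\nu(2I)$ by (N1). Hence $\lambda^p2^{h(k)-2\eps n}\le C2^{-(p-1)\alpha_0k}$, and \eqref{G} with $q=p$ yields
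\begin{equation}\label{deep}
\cost\ge\frac{2c_*}p\,k-4\eps n-C .
\end{equation}
Fix an integer $M$ with $2c_*M/p\ge d+5$. For large $n$, every tree with $k>Mn$ costs more than $dn$.

\subsection{Conventions and regularity of the weights}
Put $K=dM+3$ and $N=M'n$, where $M'$ is a fixed integer with
\begin{equation}\label{Mprime}
M'\ge M+1+5/a,\qquad c_*M'\ge2(d+K+dM+1).
\end{equation}
We fix $\eps$, and $n$ is always large. We write $x\lessapprox y$ for $x\le2^{o(n)}y$. A quantity is \emph{negligible} if it is $O(2^{-Bn})$ for every $B$. These bounds may depend on fixed parameters such as $\eps$. They are uniform in levels, cubes, frequencies, trees and thresholds. All cubes that carry weights or masses lie in a fixed large ball $\mathbf B$ around $\supp\nu$, and sums are restricted to such cubes. Let $\Xi_n'\subset\Xi_n$ be a $2^{-dn}$-net with at most $2^{Cn}$ points.

For $k\le N$, let $\Omega_k$ be the event that $|g_i|_{i,3\mathbf B}\le n^{2/3}$ for all $i\le k$. The $C^d$-norm of $g_1$ on a unit cube has Gaussian tails. So, by (P2) and a union bound, $\PP(\Omega_N^c)$ is negligible. On $\Omega_k$, for $l\le k$ and $Q\in\D_k$, the field $X_k-X_l$ oscillates by $O(n^{2/3})$ on $3Q$, and
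\begin{equation}\label{reg}
\big|(\rho_k/\rho_l)^{\pm1}\big|_{k,3Q}\lessapprox\big(\rho_k(x_Q)/\rho_l(x_Q)\big)^{\pm1}.
\end{equation}
For $l\le Mn$, let $\Omega_l'=\Omega_l\cap\{\sup_{\mathbf B}\rho_l\le2^{Kn}\}$. Since $\E[W_I]=1$, Markov's inequality and \eqref{reg} give $\PP(\Omega_l')\ge1-2^{-n}$.

\subsection{Existence of thick cubes}
For $l\le k$ and $Q\in\D_k$, put $Y_Q=(X_k-X_l)(x_Q)/\log2$, so that $\rho_k(x_Q)/\rho_l(x_Q)=2^{\gamma Y_Q-a(k-l)}$. These variables are independent of $g_1,\dots,g_l$.

\begin{lemma}\label{lem-thick}
Fix $\eta\in(0,1)$. Let $l\le k\le N$, let $v_{l+1},\dots,v_k\ge0$, and put $E_i=\frac12\sum_{l<r\le i}v_r^2$. Let $\theta$ be a measure on $\D_k$, of total mass $|\theta|>0$, such that $\theta(Q)\le2^{\eta n-E_i}|\theta|$ for $Q\in\D_i$ and $l\le i\le k$. Then, with probability at least $1-2^{-\eta n}$,
\[
\theta\Big\{Q\in\D_k:\ Y_Q\ge\sum_iv_i-C\sqrt\eta\,n\Big\}\ge2^{-E_k-\eta n}|\theta|,
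\]
where $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
We may assume that $|\theta|=1$ and $k>l$. The hypothesis forces $E_k\le Cn$. Choose levels $l=i_0<\dots<i_m=k$ with gaps at most $L=\lceil\eta n\rceil$ and with $m$ bounded in $n$. Let $F_r(Q)$ be the event
\[
(X_{i_r}-X_{i_{r-1}})(x_Q)/\log2\ge\sum_{i_{r-1}<i\le i_r}v_i .
\]
By the Gaussian tail estimate and the Cauchy--Schwarz inequality, its probability satisfies $\mathsf p_r\ge n^{-1}2^{E_{i_{r-1}}-E_{i_r}}$. Let $\Sigma$ be the $\theta$-mass of the cubes for which all the $F_r(Q)$ occur. Then $\E\Sigma=\prod_r\mathsf p_r\ge n^{-m}2^{-E_k}$.

Given $Q$ and $Q'$, let $r_0$ be the least $r<m$ with $|x_Q-x_{Q'}|\ge2^{-i_r}$, and let $r_0=m$ if there is none. By (P2), $F_r(Q)$ and $F_r(Q')$ are independent for $r>r_0$. So both cubes are counted in $\Sigma$ with probability at most $n^m2^{E_{i_{r_0}}}(\E\Sigma)^2$. For fixed $Q$ and $r_0\ge1$, the possible $Q'$ lie in $C2^{dL}$ cubes of level $i_{r_0}$. Their mass is thus at most $C2^{dL+\eta n-E_{i_{r_0}}}$. It follows that $\E[\Sigma^2]\lessapprox2^{(d+1)\eta n}(\E\Sigma)^2$.

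Let $\Psi$ be the largest $y$ with $\theta\{Q:Y_Q\ge y\}\ge2^{-E_k-\eta n}$. The Paley--Zygmund inequality gives $\PP(\Psi\ge\sum_iv_i)\ge2^{-(d+2)\eta n}$. Now $\Psi$ is $1$-Lipschitz in $(Y_Q)$ for the supremum norm, and each $Y_Q$ has variance at most $Cn$. Gaussian concentration gives first $\E\Psi\ge\sum_iv_i-C\sqrt\eta\,n$, and then the lemma.
\end{proof}

\subsection{The weighted square function}

\begin{proposition}\label{prop-S}\leavevmode
\begin{itemize}
\item[(a)] For any $(n,\eps)$-tree with $k\le Mn$, with probability $1-o(1)$,
\[
\max_JS_k(\xi_J)\ge2^{-\cost-C\sqrt\eps\,n}.
\]
\item[(b)] Let $0<s<\min\{d,\bD_\gamma^\eps(\nu)\}$. There is $c>0$ such that, with probability at least $1-2^{-cn}$, we have $S_k(\xi)\le2^{-sn}$ for all $k\le Mn$ and $\xi\in\Xi_n'$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of (a)]
Assume $\lambda>0$. Apply Lemma~\ref{lem-thick} between the levels $0$ and $j$, with $\theta=\pi$, $\eta=\eps$ and $v_i=\sqrt{2\alpha_i}$. We obtain a cube $J$, chosen as a function of $g_1,\dots,g_j$, with $\pi(J)>0$ and
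\[
\log_2W_J^2\ge\sum_{i\le j}G_1(\alpha_i)-C\sqrt\eps\,n .
\]
Apply the lemma again under $\PP_j$, between the levels $j$ and $k$, with $\theta=\pi|_J$ and $v_i=\min\{\sqrt{2\alpha_i},2\gamma\}$. By \eqref{tree}, it produces at least $2^{h(k)-h(j)-E_k-2\eps n}$ cubes $I\subset J$ charged by $\pi$. On $\Omega_N$, each of them satisfies
\[
\log_2W_I^2\ge\log_2W_J^2+\sum_{j<i\le k}(2\gamma v_i-\gamma^2)-C\sqrt\eps\,n .
\]
Hence $S_k(\xi_J)\ge\lambda^22^{\Gamma-C\sqrt\eps n}$.
\end{proof}

\begin{proof}[Proof of (b)]
Choose $\sigma>0$ with $(d+2)\sigma<\eps$ and $s':=s+(d+1)\sigma<\min\{d,\bD_\gamma^\eps(\nu)\}$. For large $n$, every tree costs more than $s'n$. Fix $k\le Mn$ and levels $0=i_0<\dots<i_m=k$, with gaps at most $L=\lceil\sigma n\rceil$ and with $m$ bounded.

\medskip\noindent\emph{Step 1. Profiles.}
A \emph{profile} is a vector of integers $V_1,\dots,V_m\in[0,n^2]$. Put $v_i=V_r/(i_r-i_{r-1})$ for $i_{r-1}<i\le i_r$, and
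\[
E_i=\tfrac12(v_1^2+\dots+v_i^2),\qquad W=2^{\gamma(v_1+\dots+v_k)-ak}.
\]
Every cube of $\D_0$ \emph{follows} the profile. A cube $Q\in\D_{i_r}$ follows it if its ancestor in $\D_{i_{r-1}}$ does, and either $V_r=0$ or $(X_{i_r}-X_{i_{r-1}})(x_Q)\ge V_r\log2$. Under $\PP_{i_{r-1}}$, the second requirement has probability at most $2^{E_{i_{r-1}}-E_{i_r}}$. On $\Omega_N$, every $I\in\D_k$ follows some profile for which $W_I\lessapprox W$.

On $\Omega_k'$, cubes with $A_I(\xi)\le2^{-Cn}$ contribute at most $2^{-dn}$ to $S_k(\xi)$. The remaining amplitudes fall into $O(n)$ ranges $[\lambda,2\lambda)$. The number of profiles is polynomial in $n$. So we may fix one profile and one $\lambda$.

\medskip\noindent\emph{Step 2. Saturated cubes.}
Let $z=\min\{1,2^{s'n}W^2\lambda^2\}$. For $\xi\in\Xi_n'$, put $f_I^\xi=z\one\{A_I(\xi)\ge\lambda\}$ for $I\in\D_k$. For $Q\in\D_{i_r}$ with $r<m$, define recursively
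\[
f_Q^\xi=\min\Big\{1,\ 2^{E_{i_r}-E_{i_{r+1}}}\sum_{Q'\in\D_{i_{r+1}},\,Q'\subset Q}f_{Q'}^\xi\Big\}.
\]
Call $Q$ \emph{saturated} if $f_Q^\xi=1$ for some $\xi\in\Xi_n'$. Give a cube of level $i$ the capacity $2^{-E_i}$. We claim that, for each $j=i_r$, the saturated cubes of level $j$ can be covered by cubes of levels $i_0,\dots,i_r$ with total capacity at most $2^{-\sigma n}$.

Suppose not. By max-flow min-cut, these cubes carry a probability measure $\pi_0$ with $\pi_0(Q)\le2^{\sigma n-E_i}$ at the levels $i=i_0,\dots,i_r$. For each saturated $J\in\D_j$, choose $\xi_J$ with $f_J^{\xi_J}=1$. Distribute a unit mass downwards from $J$, in proportion to $f^{\xi_J}$ at each step. By induction, the resulting probability measure satisfies $\pi_J(Q)\le f_Q^{\xi_J}2^{E_j-E_i}$ at the levels $i=i_r,\dots,i_m$.

Put $\pi=\sum_J\pi_0(J)\pi_J$ and $\alpha_i=v_i^2/2$. If $j<k$, add $\log_2(1/z)$ to $\alpha_k$; if $j=k$, then $z=1$. A cube of an intermediate level is a union of at most $2^{dL}$ cubes of the next chosen level. So \eqref{tree} holds, because $\sigma n+dL\le\eps n$. This tree has amplitude at least $\lambda$, and $\Gamma\ge\log_2(W^2/z)$. Its cost is therefore at most $s'n$, a contradiction.

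The claim and a union bound show that, with probability at least $1-(m+1)2^{-\sigma n}$, no saturated cube follows the profile.

\medskip\noindent\emph{Step 3. Counting.}
Let $\Sigma_r^\xi$ be the sum of $f_Q^\xi$ over the unsaturated cubes $Q\in\D_{i_r}$ that follow the profile. Consider the sum of $f_{Q'}^\xi$ over those of their subcubes $Q'\in\D_{i_{r+1}}$ that follow it. Its $\PP_{i_r}$-mean is at most $\Sigma_r^\xi$, and each $Q$ contributes at most $2^{dL}$. By (P3) and Bernstein's inequality, this sum is at most $Cn^2(\Sigma_r^\xi+2^{dL})$, for all $\xi\in\Xi_n'$, outside an event of negligible probability.

We have $\Sigma_0^\xi\le C$. So, if no saturated cube follows the profile, then $\Sigma_m^\xi\lessapprox2^{dL}$. In that case a cube with $A_I(\xi)\ge\lambda$ can follow the profile only if $z<1$, that is, only if $W^2\lambda^2=z2^{-s'n}$. The contribution of our profile and range to $S_k(\xi)$ is then $\lessapprox2^{-s'n}\Sigma_m^\xi\lessapprox2^{-(s+\sigma)n}$. Sum over profiles and ranges, and take a union bound over $k$.
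\end{proof}

\section{The main part of the proof of Theorem \ref{main}}

\noindent\textbf{Convention of notation.} In this section we fix $l\le Mn$, $\xi\in\Xi_n$, a number $t_0\ge2^{-dn}$, and a realization of $g_1,\dots,g_l$ in $\Omega_l'$. We assume that, for a constant $c_0>0$ independent of $n$,
\begin{equation}\label{hyp}
\PP_l\big(H_k(\xi)\le t_0^2\big)\ge c_0\qquad\text{for all }l\le k\le N.
\end{equation}

\subsection{Two comparison estimates}

\begin{proposition}\label{prop-comp}\leavevmode
\begin{itemize}
\item[(a)] Let $j\le l$. Outside an event of negligible $\PP_l$-probability, $H_l(\xi)\le t_0^2$ implies
\[
H_j(\xi)\lessapprox t_0^2+2^{d(l-j)}\big(S_l(\xi)+2^{-\eps n}t_0^2\big).
\]
\item[(b)] $S_l(\xi)\le2^{C\sqrt\eps n}t_0^2$.
\end{itemize}
\end{proposition}

In (a), the factor $2^{d(l-j)}$ does not multiply the first term. This allows the estimate to be iterated.

\subsection{Truncated means and exceptional cubes}
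Let $t\ge t_0$. For $l\le k\le N$ and $Q\in\D_k$, define
\[
u_k=e_\xi\rho_l\mu^{(k)},\qquad T_k=t\,2^{-a(k-l)},\qquad Z_Q=\|\varphi_Qu_k\|_k,\qquad r_Q=\E_l\min\{1,Z_Q^2/T_k^2\}.
\]
Thus $u_l=e_\xi\mu$, $u_k=w_{k+1}u_{k+1}$, and $\E_lu_k=u_\infty:=e_\xi\rho_l\nu$. The truncated measure and its mean are
\[
\widetilde u_k=\sum_{Q\in\D_k}\varphi_Qu_k\one\{Z_Q\le T_k\},\qquad\overline u_k=\E_l\widetilde u_k .
\]
The definition of $r_Q$ gives
\begin{equation}\label{rQ}
\PP_l(Z_Q>T_k)\le r_Q,\qquad\big\|\E_l[\varphi_Qu_k\one\{Z_Q\le T_k\}]\big\|_k\le T_k\sqrt{r_Q}.
\end{equation}

Let $l\le l'\le N$, and let $\cC$ be a finite family of dyadic cubes with levels in $[l,N]$. A cube is \emph{free} if it is not contained in any cube of $\cC$. For $I\in\D_l$, put $\cC_I=\{Q\in\cC:Q\subset5I\}$ and
\[
\kappa_I=c_I(\cC_I)+\sum_{k=l'}^N2^{-a(k-l)}\sum_{\substack{R\in\D_k\text{ free}\\R\subset5I}}r_R .
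\]

\begin{proposition}\label{prop-cut}\leavevmode
\begin{itemize}
\item[(a)] Let $t=t_0$ and $l'=l$. Then $\sum_{I\in\D_l}r_I\lessapprox1$, and $\cC$ can be chosen so that $\sum_I\kappa_I\lessapprox1$.
\item[(b)] Let $t=2^{C\sqrt\eps n}t_0$ with $C$ large, and let $l'=l+\lceil5\eps n/a\rceil$. Then $\cC$ can be chosen so that $\sum_I\kappa_I\le2^{-\eps(n+1)}$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop-prune}
Let $I\in\D_l$, and let $\cE\supset\cC_I$ satisfy $c_I(\cE)\le1/2$. With $\chi_k$ as in Lemma~\ref{lem-holes},
\[
\big\|\varphi_I\chi_\cE u_\infty-\varphi_I\chi_{l'}\overline u_{l'}\big\|_l\lessapprox t\Big(\kappa_I+\sqrt{\kappa_I\,c_I(\cE)}+2^{-dMn}\Big).
\]
\end{proposition}

\subsection{Derivation of Proposition \ref{prop-comp} from Propositions \ref{prop-cut} and \ref{prop-prune}}
By (N2) and \eqref{reg}, for $I\in\D_l$ and every $\cE$,
\begin{equation}\label{weight}
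\|\varphi_I\chi_\cE u_\infty\|_l\lessapprox W_I\|\varphi_I\chi_\cE e_\xi\nu\|_l\lessapprox\|\varphi_I\chi_\cE u_\infty\|_l .
\end{equation}

\emph{Part (a).} Take $t$, $l'$ and $\cC$ from Proposition~\ref{prop-cut}(a). We claim that
\begin{equation}\label{mean}
\|\varphi_I\overline u_l\|_l\lessapprox\underbrace{t\kappa_I+t2^{-dMn}}_{y_I}+\underbrace{W_IA_I(\xi)+t\sqrt{2^{-\eps n}\kappa_I}}_{z_I}.
\end{equation}
The left side is always at most $Ct$, so we may assume that $\kappa_I\le1/4$. Let $\cE^0$ be any family with $c_I(\cE^0)\le|\xi|^{-\eps}$, and put $\cE=\cE^0\cup\cC_I$. Then $c_I(\cE)\le2^{-\eps n}+\kappa_I\le1/2$ and $\chi_l=1$. Moreover, $\cE$ competes in the supremum in \eqref{amp} associated with $\cE^0$. Apply Proposition~\ref{prop-prune} and \eqref{weight}, and take the infimum over $\cE^0$. This proves \eqref{mean}.

Now write $\overline u_l=\sum_I\varphi_I\overline u_l$. For the cubes with $y_I\ge z_I$, use (N3) and the triangle inequality. For the others, use (N1) and (N4). There are at most $C2^{dMn}$ cubes, and $\sum_I\kappa_I\lessapprox1$. Hence
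\[
\|\overline u_l\|_j^2\lessapprox\Big(\sum_Iy_I\Big)^2+2^{d(l-j)}\sum_Iz_I^2\lessapprox t^2+2^{d(l-j)}\big(S_l(\xi)+2^{-\eps n}t^2\big).
\]
By (N3), the summands of $\widetilde u_l$ have $\|\cdot\|_j$-norm at most $Ct$, and their second moments add up to at most $Ct^2\sum_Ir_I\lessapprox t^2$. By (P3) and Bernstein's inequality, $\|\widetilde u_l-\overline u_l\|_j\lessapprox t$ outside an event of negligible probability. Finally, if $H_l(\xi)\le t^2$, then nothing is truncated and $\widetilde u_l=e_\xi\mu$. We conclude by (N4).

\emph{Part (b).} Take $t$, $l'$ and $\cC$ from Proposition~\ref{prop-cut}(b). Then $\cC_I$ competes in the infimum in \eqref{amp}. Let $\cE\supset\cC_I$ satisfy $c_I(\cE)\le1/2$. Only free cubes $R\in\D_{l'}$ inside $3I$ contribute to $\varphi_I\chi_{l'}\overline u_{l'}$. So (N2), (N3), \eqref{rQ} and the Cauchy--Schwarz inequality give
\[
\|\varphi_I\chi_{l'}\overline u_{l'}\|_l\le C\sum_RT_{l'}\sqrt{r_R}\le Ct\,2^{d(l'-l)/2}\sqrt{\kappa_I}.
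\]
By Proposition~\ref{prop-prune} and \eqref{weight}, $W_IA_I(\xi)\lessapprox t\,(2^{C\eps n}\sqrt{\kappa_I}+2^{-dMn})$. Square this and sum over $I$. \qed

\subsection{Proof of Proposition \ref{prop-cut}}
Fix $k\in[l',N]$.

\medskip\noindent\emph{Step 1. Thick cubes are rarely truncated.}
By \eqref{hyp}, with $\PP_l$-probability at least $c_0/3$, both $\Omega_k$ and $\PP_k(H_k(\xi)\le t_0^2)\ge c_0/2$ hold. Fix such a realization, and put
\[
\Sigma=\sum_{Q\in\D_k}\min\big\{1,\ 2^{\gamma Y_Q-a(k-l)}Z_Q/t_0\big\}^2 .
\]
Since $e_\xi\mu=(\rho_k/\rho_l)u_k$, (N2) and \eqref{reg} show that $\Sigma\lessapprox1$ with $\PP_k$-probability at least $c_0/2$. By (P3), the $\PP_k$-variance of $\Sigma$ is at most $C\,\E_k\Sigma$. Chebyshev's inequality now gives $\E_k\Sigma\lessapprox1$.

Under $\PP_l$, the variables $Z_Q$ are independent of $g_{l+1},\dots,g_k$. Use $\min\{1,xy\}\ge\min\{1,x\}\min\{1,y\}$ and $2a=\gamma^2$. We find that, with $\PP_l$-probability at least $c_0/3$,
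\begin{equation}\label{risk}
\sum_{Q\in\D_k}r_Q\,\min\Big\{1,\ \frac t{t_0}\,2^{\gamma(Y_Q-\gamma(k-l))}\Big\}^2\lessapprox1 .
\end{equation}

\medskip\noindent\emph{Step 2. The maximal flow.}
Give the capacity $2^{-a(i-l)}$ to the cubes of level $i\in[l,k)$, and the capacity $2^{-a(k-l)}r_Q$ to $Q\in\D_k$. Let $\theta_k$ be a measure on $\D_k$ of maximal mass under these constraints. Under $\PP_l$ it is deterministic.

In case (a), suppose that $|\theta_k|\ge1$. Apply Lemma~\ref{lem-thick} with $v_i=\gamma$, so that $E_i=a(i-l)$, and with any fixed $\eta$. Since $r_Q\ge2^{a(k-l)}\theta_k(Q)$, the left side of \eqref{risk} is at least $2^{-C\sqrt\eta n}|\theta_k|$ with probability $1-o(1)$. As $\eta$ is arbitrary, $|\theta_k|\lessapprox1$. For $k=l$ this says that $\sum_Ir_I\lessapprox1$.

In case (b), suppose that $|\theta_k|\ge2^{-2\eps n}$. Apply Lemma~\ref{lem-thick} with $\eta=2\eps$, with $v_i=0$ for $i\le l'$, and with $v_i=\gamma$ for $i>l'$. With probability $1-o(1)$, the cubes with $Y_Q\ge\gamma(k-l)-C\sqrt\eps\,n$ have $\theta_k$-mass at least $2^{-a(k-l')-4\eps n}$. For these cubes the minimum in \eqref{risk} equals $1$, by the choice of $t$. The left side of \eqref{risk} is then at least $2^{a(l'-l)-4\eps n}\ge2^{\eps n}$, which is impossible. Hence $|\theta_k|\le2^{-2\eps n}$.

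\medskip\noindent\emph{Step 3. The minimal cut.}
Take a cut of total capacity $|\theta_k|$, and let $\cC^k$ consist of its cubes of level less than $k$. Every cube of $\D_k$ that is not contained in a cube of $\cC^k$ belongs to the cut. Therefore $\cC=\bigcup_{k=l'}^N\cC^k$ satisfies
\[
\sum_I\kappa_I\le5^d\sum_{k=l'}^N|\theta_k| .
\]
Since $N=O(n)$, both parts follow. \qed

\subsection{Proof of Proposition \ref{prop-prune}}
We start from the identity
\begin{align*}
\chi_\cE u_\infty-\chi_{l'}\overline u_{l'}={}&\sum_{k=l'}^{N-1}\chi_{k+1}(\overline u_{k+1}-\overline u_k)+\sum_{k=l'}^{N-1}(\chi_{k+1}-\chi_k)\overline u_k\\
&+\chi_N(u_\infty-\overline u_N)+(\chi_\cE-\chi_N)u_\infty .
\end{align*}
We multiply it by $\varphi_I$ and estimate each part in the norm $\|\cdot\|_l$.

\medskip\noindent\emph{Step 1. Truncated means at consecutive levels.}
Let $Q\in\D_k$. Call $R\in\D_k\cup\D_{k+1}$ a \emph{neighbor} of $Q$ if $\varphi_R\varphi_Q\not\equiv0$. Then $R\subset3Q$ and $2Q\subset9R$. Let $r_Q^*$ be the sum of $r_R$ over the neighbors of $Q$. Under $\PP_l$, the weight $w_{k+1}$ has mean one and is independent of $\widetilde u_{k+1}$. Hence
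\[
\varphi_Q(\overline u_{k+1}-\overline u_k)=\E_l\big[\varphi_Q(w_{k+1}\widetilde u_{k+1}-\widetilde u_k)\big].
\]
Since $u_k=w_{k+1}u_{k+1}$, the integrand vanishes unless some neighbor of $Q$ is truncated. By \eqref{rQ}, this has probability at most $r_Q^*$. By (N2), the $\|\cdot\|_k$-norm of the integrand is always at most $CT_k(1+|w_{k+1}|_{k,3Q})$. The variable $|w_{k+1}|_{k,3Q}$ has log-normal tails, uniformly in $k$ and $Q$. So its values above $2^{n^{3/4}}$ contribute a negligible amount $\delta_n$ to its mean, and
\begin{equation}\label{defect}
\|\varphi_Q(\overline u_{k+1}-\overline u_k)\|_k\lessapprox T_k\,(r_Q^*+\delta_n).
\end{equation}

\medskip\noindent\emph{Step 2. The first sum.}
Suppose that $Q\in\D_k$ and $\varphi_I\varphi_Q\chi_{k+1}\not\equiv0$. Then $Q\subset3I$, and every neighbor $R$ of $Q$ lies in $5I$. Moreover, $R$ is free. Indeed, if $R\subset Q'\in\cC$, then $Q'\in\cC_I\subset\cE$ has level at most $k+1$. So $\chi_{k+1}$ would vanish on $9Q'\supset2Q$.

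Split the $k$-th term with $(\varphi_Q)_{Q\in\D_k}$, and use (N2), (N3), Lemma~\ref{lem-holes}(a) and \eqref{defect}. There are at most $2^{Cn}$ cubes $Q$ in all. So the first sum contributes $\lessapprox t(\kappa_I+2^{-dMn})$.

\medskip\noindent\emph{Step 3. The second sum.}
Let $\mathcal R_k$ be the set of $R\in\D_k$ with $\varphi_I\varphi_R(\chi_{k+1}-\chi_k)\not\equiv0$. Then $\#\mathcal R_k\le C\#\cE_{k+1}$. These cubes lie in $3I$. They are free, because $\chi_k$ does not vanish identically on $2R$. By (N2), (N3), \eqref{rQ} and the Cauchy--Schwarz inequality, the second sum contributes at most
\[
Ct\sum_k\sum_{R\in\mathcal R_k}2^{-a(k-l)}\sqrt{r_R}\le Ct\Big(\sum_k2^{-a(k-l)}\#\mathcal R_k\Big)^{1/2}\kappa_I^{1/2}\le Ct\sqrt{c_I(\cE)\,\kappa_I}.
\]

\medskip\noindent\emph{Step 4. The last two terms.}
Here we use total variation and (N1). We have
\[
u_\infty-\overline u_N=\sum_{Q\in\D_N}\E_l\big[\varphi_Qu_N\one\{Z_Q>T_N\}\big].
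\]
On $\Omega_l'$, both $Z_Q$ and the total variation of $\varphi_Qu_N$ are at most $C2^{Kn}\mu^{(N)}(2Q)$. By Lemma~\ref{lem-mom} and $t\ge2^{-dn}$, the total variation of $u_\infty-\overline u_N$ is at most
\[
CT_N^{1-p}\,2^{Kpn}\,2^{-(p-1)\alpha_0N}\le Ct\,2^{(d+K)pn-c_*N}.
\]
By Lemma~\ref{lem-holes}(b), the total variation of $(\chi_\cE-\chi_N)u_\infty$ is at most $Ct\,2^{(d+K)n-c_*N/p}$. By \eqref{Mprime}, both bounds are at most $t2^{-dMn}$. \qed

\section{Proof of Theorem \ref{main}}

The theorem follows from the next two lemmas by letting $\eps\downarrow0$ along a sequence.

\subsection{Lower bound of the Fourier dimension}

\begin{lemma}
Almost surely, $\dim_F(\mu)\ge\min\{d,\bD_\gamma^\eps(\nu)\}$.
\end{lemma}

\begin{proof}
Let $0<s<\min\{d,\bD_\gamma^\eps(\nu)\}$ and $0<\sigma<\eps/d$. Put $L=\lceil\sigma n\rceil$ and $l_r=\max\{0,Mn-rL\}$. We prove the following by induction on $r\le\lceil M/\sigma\rceil$. There are $c>0$ and deterministic numbers $t_0=t_0(n,r)$, with $2^{(d\sigma-s)n}\le t_0^2\lessapprox2^{(d\sigma-s)n}$, such that
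\[
\mathcal G_r=\{H_k(\xi)\le t_0^2\text{ for all }k\ge l_r\text{ and }\xi\in\Xi_n'\}
\]
has probability at least $1-2^{-cn}$.

For $k\ge Mn$, (N1) gives
\[
H_k(\xi)\le C\sum_{I\in\D_k}\mu(I)^2\le C\Big(\sum_{I\in\D_{Mn}}\mu(I)^p\Big)^{2/p}.
\]
By Lemma~\ref{lem-mom} and the choice of $M$, this is at most $C2^{-dn}$ with probability at least $1-2^{-n}$. This settles $r=0$.

Assume the statement for $r$, and let $l=l_r$. By Markov's inequality and Proposition~\ref{prop-S}(b), the following all hold outside an event of exponentially small probability: $\mathcal G_r$, $\Omega_l'$, $\PP_l(\mathcal G_r)\ge1/2$, and $S_l\le2^{-sn}$ on $\Xi_n'$. The last three conditions depend only on $g_1,\dots,g_l$, and they give \eqref{hyp} with $c_0=1/2$. Apply Proposition~\ref{prop-comp}(a) to every $\xi\in\Xi_n'$ and every $j\in[l_{r+1},l]$. Outside a further event of negligible probability,
\[
H_j(\xi)\lessapprox t_0^2+2^{dL}\big(2^{-sn}+2^{-\eps n}t_0^2\big)\lessapprox t_0^2 .
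\]
This is the statement for $r+1$.

At the last step $l_r=0$, and $|\widehat\mu(\xi)|^2\le CH_0(\xi)$ by (N3). The function $\widehat\mu$ is Lipschitz, and $\Xi_n'$ is a $2^{-dn}$-net. The Borel--Cantelli lemma now gives $\dim_F(\mu)\ge s-d\sigma$ almost surely. Let $\sigma\downarrow0$ and let $s$ increase.
\end{proof}

\subsection{Upper bound of the Fourier dimension}

\begin{lemma}
Almost surely, $\dim_F(\mu)\le\bD_\gamma^\eps(\nu)+C\sqrt\eps$.
\end{lemma}

\begin{proof}
Let $s\in[0,d)$ be rational, and suppose that $|\widehat\mu(\xi)|^2=O(|\xi|^{-s})$ with positive probability. It suffices to show that $s\le\bD_\gamma^\eps(\nu)+C\sqrt\eps$. By Lemma~\ref{lem-decay} and (N4), there are $C_0\ge1$ and $c_0>0$ such that
\[
\mathcal G=\{H_k(\xi)\le C_02^{-sn}\text{ for all }n,k\ge0\text{ and }\xi\in\Xi_n\}
\]
has probability at least $2c_0$.

Take any $(n,\eps)$-tree with $k\le Mn$. The event $\{\PP_k(\mathcal G)\ge c_0\}$ has probability at least $c_0$. For large $n$, some realization therefore lies in this event, in $\Omega_k'$, and in the event of Proposition~\ref{prop-S}(a). For this realization, \eqref{hyp} holds with $l=k$ and $t_0^2=C_02^{-sn}$, for every $\xi\in\Xi_n$. By Proposition~\ref{prop-comp}(b),
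\[
2^{-\cost-C\sqrt\eps n}\le\max_JS_k(\xi_J)\le C_02^{-sn+C\sqrt\eps n}.
\]
Thus $\cost\ge(s-C\sqrt\eps)n$ for large $n$. By \eqref{deep}, the same holds when $k>Mn$.
\end{proof}

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{cor-iff}}
Suppose that $\bD_\gamma^\eps(\nu)>s>0$ for some $\eps$. The trees with $k=0$ show that $A_I(\xi)<2^{-sn/2}$ for $I\in\D_0$, $\xi\in\Xi_n$ and large $n$. So $\|\varphi_I\chi_\cE e_\xi\nu\|_0\le2^{-sn/2}$ for some $\cE$ whose cubes all have level at least $\eps n/a$. By (N3) and Lemma~\ref{lem-holes}(b),
\[
|\widehat\nu(\xi)|\le C2^{-sn/2}+C2^{-c_*\eps n/(ap)} .
\]

Conversely, suppose that $|\widehat\nu(\xi)|^2=O(|\xi|^{-\beta})$ with $0<\beta<d$. Use Lemma~\ref{lem-holes}(b),(c) with $i=\lfloor\beta n/(4a)\rfloor$, together with Lemma~\ref{lem-decay} and (N4). This gives $A_I(\xi)\le C2^{-\sigma_0n}$ for all cubes of level at most $i$, where $\sigma_0>0$ does not depend on $\eps$. Fix $\sigma\in(0,\beta/(4a))$ with $(d+\gamma^2)\sigma\le\sigma_0$.

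If a tree of finite cost has $k\le\sigma n$, then \eqref{G} with $q=2$ and \eqref{many} give $\Gamma\le h(k)+\gamma^2k\le(\sigma_0+2\eps)n+C$. So its cost is at least $(\sigma_0-2\eps)n-C$. If $k>\sigma n$, use \eqref{deep}. For small $\eps$ we obtain $\bD_\gamma^\eps(\nu)>0$. \qed

\subsection{Proof of Corollary \ref{cor-frost}}
Let $0<\beta<\dim_F(\nu)$, $q=\sqrt{\alpha/a}>1$ and $\vartheta=(1-1/q)^2$. Take a tree with amplitude $\lambda=2^{-\Lambda}>0$. Apply Lemma~\ref{lem-holes}(c) to $u=e_{\xi_J}\nu$ with $i=k+y$. Its last term is at most $C2^{-\alpha k-(\alpha-a)y}$. Let $y\ge0$ be the least integer for which this bound is at most $\lambda/2$. By minimality, or by $A_I\le C\nu(2I)$ when $y=0$,
\begin{equation}\label{f1}
\Lambda\ge\alpha k+(\alpha-a)y-C .
\end{equation}
For each $I\subset J$ charged by $\pi$, the Cauchy--Schwarz inequality gives
\[
\lambda\le C\sum_{r=k}^{k+y}2^{a(r-k)/2}\Big(\sum_{R\in\D_r,\,R\subset3I}\|\varphi_Re_{\xi_J}\nu\|_r^2\Big)^{1/2}.
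\]
Fix one $J$, and take the $\ell^2$-norm over these cubes $I$. There are at least $2^{h(k)-h(j)-\eps n}$ of them. By (N4) and Lemma~\ref{lem-decay},
\begin{equation}\label{f2}
2\Lambda\ge h(k)-h(j)+\beta n-ay-\eps n-C .
\end{equation}
Since $\nu$ is finite, \eqref{many} gives
\begin{equation}\label{f3}
\Lambda\ge h(k)-2\eps n-C .
\end{equation}
Add \eqref{f1}, \eqref{f2} and \eqref{f3} with the weights $2(q-1)/q^2$, $\vartheta$ and $2/q$. The left sides add up to $2\Lambda$. The coefficient of $y$ is $a\vartheta(2q+1)\ge0$. Therefore
\[
2\Lambda\ge\vartheta\beta n+\Big[\tfrac2qh(k)+\vartheta\big(h(k)-h(j)\big)+(q-1)\gamma^2k\Big]-5\eps n-C .
\]
Since $2/q+\vartheta\ge\max\{1,2/q\}$, the bracket is at least $\Gamma$ by \eqref{G}. Hence $\bD_\gamma(\nu)\ge\vartheta\beta$. \qed

\subsection{Proof of Corollary \ref{cor-salem}}
We record two facts, which also serve in the next subsection. First, taking $v=\gamma$ in the definition of $G_2$ shows that $0<D_\gamma(\alpha)\le\alpha-a$ for $\alpha>a$. Second, let $I\in\D_n$ and $\xi\in\Xi_n$. Then $|e_{-\xi}|_{n,\R^d}\le C$, so (N2) and (N3) give
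\begin{equation}\label{coh}
A_I(\xi)\ge C^{-1}\inf_{c_I(\cE)\le2^{-\eps n}}\nu\Big(I\setminus\bigcup_{Q\in\cE}11Q\Big).
\end{equation}

Let $0<\sigma<\min\{\eps/2,\alpha-a\}$ and $s=\alpha-\sigma$.

\emph{A cheap tree.} Fix a cube of $\D_0$ of positive mass. Let $\pi(I)$ be proportional to $\nu(I)$ on those of its subcubes $I\in\D_n$ with $\nu(I)\ge2^{-(\alpha+\sigma)n}$. By the bound on the box dimension, the discarded cubes have total mass $o(1)$. So $j=0$, $k=n$ and $\alpha_i=\alpha$ define a tree, with any frequency. The holes in \eqref{coh} have mass at most $C_s2^{-(\eps+s)n}$, so $\lambda\ge C^{-1}2^{-(\alpha+\sigma)n}$. The cost is at most $(D_\gamma(\alpha)+2\sigma)n+C$.

\emph{All trees.} By \eqref{locsalem} and Lemma~\ref{lem-decay}, $\|\varphi_Re_\xi\nu\|_r\lessapprox2^{-s(r+n)/2}$ for $R\in\D_r$. For $I\in\D_k$, use Lemma~\ref{lem-holes} with $i=n$ if $k\le n$, and $A_I\le C\nu(2I)$ otherwise. We get
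\[
A_I(\xi)\lessapprox2^{-sk-\min\{s/2,\,s-a\}(n-k)_+}.
\]
Consider a tree of finite cost with $k\le Mn$. By \eqref{many}, $h(k)\le\alpha k+3\eps n$. Bounding $G_2$ by its tangent at $\alpha$ gives $\Gamma\le kG_2(\alpha)+C\eps n$. Hence
\[
\cost\ge kD_\gamma(\alpha)+(\alpha-a)(n-k)_+-C\eps n\ge(D_\gamma(\alpha)-C\eps)n .
\]
Together with \eqref{deep}, this proves that $\bD_\gamma(\nu)=D_\gamma(\alpha)$.

\emph{Brownian motion.} Let $\nu=\int_0^\tau\delta_{B_t}\,\mathrm{d}t$ and $0<s<2$. The bound on the box dimension follows from the H\"older continuity of $B$. In the plane, almost surely, all discs of small radius $r$ have mass $O(r^2\log^2r)$ \cite{DPRZ01}. The same bound follows for $d\ge3$ by projection. This gives the first half of \eqref{locsalem}, and also the second half when $Q\in\D_i$ and $|\zeta|\le2^i$.

For $|\zeta|\ge2^i$, It\^o's formula for $F=\varphi_Qe_\zeta$ yields
\[
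2\pi^2|\zeta|^2\,|\widehat{\varphi_Q\nu}(\zeta)|\le2+C2^i|\zeta|\,\nu(2Q)+\Big|\int_0^\tau\nabla F(B_t)\cdot\mathrm{d}B_t\Big| .
\]
The stochastic integral has quadratic variation at most $C|\zeta|^2\nu(2Q)$. Fix $C_1$. The probability that $\nu(2Q)\le C_12^{-si}$ while the integral exceeds $2^{-si/2}|\zeta|^{2-s/2}$ in modulus is at most $4\exp(-c|\zeta|^{2-s}/C_1)$. This is summable over $m$, over $i\le m$, over the relevant $Q\in\D_i$, and over $\zeta$ in a $2^{-2m}$-net of $\Xi_m$. The other two terms on the right are also $O(2^{-si/2}|\zeta|^{2-s/2})$. The Borel--Cantelli lemma and the uniform Lipschitz continuity of $\widehat{\varphi_Q\nu}$ now give \eqref{locsalem}. \qed

\subsection{Proof of Corollary \ref{cor-insert}}
The density lies in $L^p$ for $p<d/b$, so \eqref{sub} holds.

\emph{Two cheap trees.} Take $j=0$ and $k=n$. First, let $\alpha_i=d$, and let $\pi$ be uniform on the subcubes of a fixed dyadic cube on which the density is bounded above and below. Second, let $\alpha_i=0$, and let $\pi$ be the unit mass at $2^{-n}[1,2)^d$. In both cases, the holes in \eqref{coh} remove a fraction $O(2^{-\eps n})$ of $\nu(I)$. The two costs are $D_\gamma(d)n+O(1)$ and $(2(d-b)+\gamma^2)n+O(1)$.

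\emph{All trees.} Let $I\in\D_k$. In \eqref{amp} take $\cE=\{Q_0\}$, where $Q_0\ni0$ has level $k+\lceil\eps(n+1)/a\rceil$. The density $f$ of $\omega_{Q_0}\nu$ satisfies $|f|_{k,5I}\le2^{C\eps n}|x_I|^{-b}$. Let $R\in\D_r$ with $R\subset3I$ and $k\le r\le n$. Duality with $H^d$ and $d$ integrations by parts give $\|\varphi_Rfe_\xi\|_r\le2^{C\eps n}|x_I|^{-b}2^{-dn}$. For $k\le n$, apply Lemma~\ref{lem-holes}(c) to the remaining holes, with $u=fe_\xi\,\mathrm{d}x$ and $i=n$. For $k>n$, use (N1). We obtain
\[
A_I(\xi)\le2^{C\eps n}\,|x_I|^{-b}\,2^{-dk-(d-a)(n-k)_+}.
\]

Consider a tree of finite cost with $k\le Mn$. Choose $m\in\{0,\dots,k\}$ so that the largest $|x_I|$ on the support of $\pi$ is comparable to $2^{-m}$. By \eqref{many}, $h(m)\le3\eps n$ and $h(k)\le d(k-m)+3\eps n$. For $i\le m$, use \eqref{G} with $q=\sqrt\eps$. For $i>m$, use the tangent of $G_2$ at $d$. This gives $\Gamma\le-\gamma^2m+(k-m)G_2(d)+C\sqrt\eps\,n$. Consequently,
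\[
\cost\ge m\big(2(d-b)+\gamma^2\big)+(k-m)D_\gamma(d)+2(d-a)(n-k)_+-C\sqrt\eps\,n .
\]
Since $2(d-a)\ge D_\gamma(d)$, the right side is at least
\[
n\min\{D_\gamma(d),\,2(d-b)+\gamma^2\}-C\sqrt\eps\,n .
\]
Trees with $k>Mn$ are covered by \eqref{deep}, and Theorem~\ref{main} completes the proof. \qed

\begin{thebibliography}{CHQW24}

\bibitem[Ber15]{Ber15} N. Berestycki, \emph{Diffusion in planar Liouville quantum gravity}, Ann. Inst. Henri Poincar\'e Probab. Stat. 51 (2015).

\bibitem[Ber17]{Ber17} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem[BD17]{BD17} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).

\bibitem[CFQ26]{CFQ26} Y. Cai, X. Fang and H. Qu, \emph{Exact Fourier dimensions of dyadic Mandelbrot cascades on curves of nonvanishing curvature under minimal integrability}, arXiv:2606.11758.

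\bibitem[CCP87]{CCP87} D. Capocaccia, M. Cassandro and P. Picco, \emph{On the existence of thermodynamics for the generalized random energy model}, J. Stat. Phys. 46 (1987).

\bibitem[CHQW24]{CHQW24} X. Chen, Y. Han, Y. Qiu and Z. Wang, \emph{Harmonic analysis of Mandelbrot cascades -- in the context of vector-valued martingales}, arXiv:2409.13164.

\bibitem[CLQ25]{CLQ25} Y. Chen, Z. Lin and Y. Qiu, \emph{Exact values of Fourier dimensions of Gaussian multiplicative chaos on high dimensional torus}, arXiv:2507.23494.

\bibitem[CLS25]{CLS25} C. Chen, B. Li and V. Suomala, \emph{Fourier dimension of Mandelbrot multiplicative cascades}, Comm. Math. Phys. (2025).

\bibitem[DPRZ01]{DPRZ01} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, \emph{Thick points for planar Brownian motion and the Erd\H{o}s--Taylor conjecture on random walk}, Acta Math. 186 (2001).

\bibitem[Der85]{Der85} B. Derrida, \emph{A generalization of the random energy model which includes correlations between energies}, J. Physique Lett. 46 (1985).

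\bibitem[FJ19]{FJ19} K. Falconer and X. Jin, \emph{Exact dimensionality and projection properties of Gaussian multiplicative chaos measures}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[GRV16]{GRV16} C. Garban, R. Rhodes and V. Vargas, \emph{Liouville Brownian motion}, Ann. Probab. 44 (2016).

\bibitem[GV23]{GV23} C. Garban and V. Vargas, \emph{Harmonic analysis of Gaussian multiplicative chaos on the circle}, arXiv:2311.04027.

\bibitem[HP70]{HP70} R. Harvey and J. Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970).

\bibitem[Kah85]{Kah85} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem[Led01]{Led01} M. Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.

\bibitem[LQT24]{LQT24} Z. Lin, Y. Qiu and M. Tan, \emph{Harmonic analysis of multiplicative chaos Part I: the proof of Garban-Vargas conjecture for 1D GMC}, arXiv:2411.13923.

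\bibitem[LQT25]{LQT25} Z. Lin, Y. Qiu and M. Tan, \emph{Harmonic analysis of multiplicative chaos Part II: a unified approach to Fourier dimensions}, arXiv:2505.03298.

\bibitem[Lyo92]{Lyo92} R. Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. 20 (1992).

\bibitem[LP16]{LP16} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge Univ. Press, 2016.

\bibitem[OV26]{OV26} M.-A. Orsoni and W. Verreault, \emph{Fourier decay of Gaussian multiplicative chaos and boundary geometry}, arXiv:2609.11761.

\bibitem[Pin94]{Pin94} I. Pinelis, \emph{Optimum bounds for the distributions of martingales in Banach spaces}, Ann. Probab. 22 (1994).

\bibitem[RS26]{RS26} D. Ryou and V. Suomala, \emph{Fourier dimension of Mandelbrot cascades on planar curves}, arXiv:2603.25615.

\bibitem[Sha16]{Sha16} A. Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. 270 (2016).

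\bibitem[vBE65]{vBE65} B. von Bahr and C.-G. Esseen, \emph{Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$}, Ann. Math. Statist. 36 (1965).

\end{thebibliography}
\end{document}
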